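\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Stab}{\mathrm{Stab}}

\begin{document}
\title{Lifting degrees of surfaces in hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the degree of the finite cover needed to embed a $\pi_1$-injective surface in a closed hyperbolic $3$-manifold $M$. Such a cover exists by Agol's theorem. For surfaces of genus at most $g$, we show that
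\begin{enumerate}
\item degree $g^{Cg}$ always suffices, where $C$ depends only on $M$;
\item for a suitable $M$, there are quasi-Fuchsian surfaces which require degree $g^{cg}$;
\item for every $M$, there are quasi-Fuchsian surfaces which require degree $\exp(c\sqrt{g/\log g})$.
\end{enumerate}
Thus the linear bound known for curves on surfaces has no polynomial analogue in any closed hyperbolic $3$-manifold. The same lower bounds hold for the index needed to separate a surface subgroup from an element of bounded length, and for the diameter of its convex core.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\bH^3$ be a closed orientable hyperbolic $3$-manifold. By an \textit{essential surface} in $M$ we mean a $\pi_1$-injective map $S\to M$, where $S$ is a closed connected orientable surface of genus at least $2$. An \textit{elevation} of $S$ to a finite cover $M'\to M$ is a component of the pulled back cover of $S$, together with its map to $M'$. The \textit{lifting degree} $\deg(S)$ is the least degree of a cover in which some elevation of $S$ is homotopic to an embedding. Our aim is to determine how large $\deg(S)$ can be in terms of the genus of $S$.

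Essential surfaces exist by work of Kahn--Markovi\'c \cite{KM12a}. Building on work of Wise \cite{Wise}, Agol \cite{Agol} proved that their lifting degrees are finite, and this settled the virtual Haken conjecture. One dimension lower, finiteness is a theorem of Scott \cite{Scott}, and the quantitative problem is well understood. Patel \cite{Patel} showed that a closed geodesic on a fixed surface becomes simple in a cover of degree linear in its length, and Gaster \cite{Gaster} showed that linear growth occurs.

In dimension three, the known estimates concern a fixed subgroup. Bou-Rabee--Hagen--Patel \cite{BHP} showed that a nontrivial $\gamma\in\Gamma$ lies outside a subgroup of index linear in the word length of $\gamma$. Hagen--Patel \cite{HP} showed that $\gamma$ can be separated from a quasiconvex subgroup $H\not\ni\gamma$ in polynomial index, with constants that depend on $H$; see \cite{DFP} for a survey. To bound $\deg(S)$ by the genus, one needs to know this dependence. As far as we know, neither an explicit upper bound in terms of the genus nor an obstruction to a polynomial bound was previously available.

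We first give an upper bound, in which $S$ itself lifts.

\begin{theorem}\label{thm:upper}
For every $M$ there is $C>0$ so that each essential surface of genus $g$ lifts, in a cover of degree at most $g^{Cg}$, to a map homotopic to an embedding.
\end{theorem}

Our main result is that this bound is sharp, apart from the value of the constant.

\begin{theorem}\label{thm:factorial}
There are a closed hyperbolic $3$-manifold $M$ and $c>0$ so that, for all large $g$, $M$ contains a quasi-Fuchsian surface $S$ of genus at most $g$ with
\[ \deg(S)\ge g^{cg}. \]
\end{theorem}

The manifold in Theorem \ref{thm:factorial} is built for the purpose. However, a polynomial bound fails in every manifold.

\begin{theorem}\label{thm:every}
For every $M$ there is $c>0$ so that, for all large $g$, $M$ contains a quasi-Fuchsian surface $S$ of genus at most $g$ with
\[ \deg(S)\ge \exp\Big(c\sqrt{g/\log g}\Big). \]
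\end{theorem}

\subsection{Separability and convex cores}

The same surfaces show that subgroup separability in $\Gamma$ can require a very large index even when the element to be excluded is short.

\begin{theorem}\label{thm:sep}
In the setting of Theorem \ref{thm:factorial} or Theorem \ref{thm:every}, let $B(g)$ denote the stated lower bound. There is a finite set $E\subset\Gamma$, independent of $g$, so that $c$, $S$ and its fundamental group $H<\Gamma$ can be chosen with the following further properties.
\begin{enumerate}
\item Some $\gamma\in E\setminus H$ lies in every subgroup of index less than $B(g)$ which contains $H$.
\item The convex core of $H\backslash\bH^3$ has diameter at least $B(g)$.
\end{enumerate}
\end{theorem}

\subsection{Questions}

Theorems \ref{thm:upper} and \ref{thm:factorial} determine the best bound valid for all manifolds. For an individual manifold we do not close the gap between Theorems \ref{thm:upper} and \ref{thm:every}.

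\begin{question}
Does the conclusion of Theorem \ref{thm:factorial} hold for every $M$?
\end{question}

Our examples are highly structured, and they say nothing about typical surfaces.

\begin{question}
Is $\deg(S)$ bounded by a polynomial in $g$ for most of the essential surfaces of genus at most $g$?
\end{question}

\subsection{Outline of the proofs}

Theorem \ref{thm:upper} is proved in Section \ref{sec:upper} by counting. Near each point of the convex core of $H\backslash\bH^3$, the group $H$ is carried by a graph with $O(g)$ short edges. There are only $g^{O(g)}$ such graphs in $M$, as in the counts of surface subgroups by Masters \cite{Masters} and Kahn--Markovi\'c \cite{KM12b}. As in the covering theorem of Thurston and Canary \cite{Canary}, a repeated graph produces an element normalizing $H$. This bounds the size of the core, and the canonical completion of Haglund--Wise \cite{HW} then provides the cover.

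For the lower bounds we work in a fibered manifold and use surfaces that are almost tangent to the fibers. Immersed surfaces transverse to a suspension flow were studied by Cooper--Long--Reid \cite{CLR}. Ours can be pushed along the flow for a very long time $T$ without growing, and yet they are not virtual fibers. Along the way they display about $T$ different permutation representations of one fixed subgroup of $\Gamma$. A cover in which the surface embeds must contain the nontrivial part of each of these representations, so its degree is at least about $T$. Section \ref{sec:necks} reduces all of this to the construction of a group action with a long, thin \textit{neck}.

In Section \ref{sec:factorial} we obtain a neck from an automorphism of a free group which runs a program. The program lists all permutations of $n$ symbols, and it disturbs the surface only when the list is finished. We borrow three ideas from complexity theory: computing with words in permutations, as in Barrington \cite{Barrington}; Bennett's method of making a computation reversible \cite{Bennett}; and the tour of a configuration tree used by Lange--McKenzie--Tapp \cite{LMT}.

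In Section \ref{sec:every} we obtain necks for an arbitrary manifold. The mechanism there is the spirality by which Rubinstein--Wang \cite{RW} produced surfaces in graph manifolds that never embed in finite covers; see also Liu \cite{Liu}. We arrange for the spirality to be extremely close to, but different from, $1$.

\section{Preliminaries}

Permutations, and groups acting on discrete sets, act on the right. We fix a basepoint $o\in\bH^3$.

\subsection{Surface subgroups}\label{subsec:surf}

Let $S$ be an essential surface with fundamental group $H<\Gamma$. By work of Thurston \cite{Notes} and Bonahon \cite{Bonahon}, $H\backslash\bH^3$ is homeomorphic to $S\times\bR$, and there are two possibilities. Either $S$ is \textit{quasi-Fuchsian}, so that the limit set of $H$ is a Jordan curve and the convex core is compact; or $S$ is a \textit{virtual fiber}, so that a finite index subgroup of $H$ is the fiber group of a fibered finite cover of $M$. In the second case the convex core is all of $H\backslash\bH^3$, and the Schreier graph of $H\backslash\Gamma$ has linear growth.

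The following is the standard consequence of interpolating between simplicial hyperbolic surfaces, each of which is replaced by a smooth hyperbolic surface using Ahlfors' lemma; see \cite[\S9.5]{Notes}, \cite{Canary} and \cite{CM}.

\begin{theorem}\label{thm:filling}
Every point of the convex core of $H\backslash\bH^3$ lies within distance $1$ of the image of a $1$-Lipschitz homotopy equivalence $Y\to H\backslash\bH^3$, where $Y$ is a closed hyperbolic surface.
\end{theorem}

If $S$ is an essential surface in a finite cover $M_1$ of $M$, its lifting degree over $M$ is at least its lifting degree over $M_1$, since covers of $M$ can be pulled back to $M_1$. The same remark applies to Theorem \ref{thm:sep}. We may therefore pass to finite covers when proving lower bounds.

\subsection{Special cube complexes}\label{subsec:special}

By \cite{KM12a,BW,Agol}, $\Gamma$ has a finite index normal subgroup $\Gamma_0=\pi_1(\mathcal C)$, where $\mathcal C$ is a compact cube complex with a local isometry to the Salvetti complex of a right-angled Artin group. Moreover, $M$ virtually fibers, and $\Gamma$ has finite index subgroups mapping onto free groups of any finite rank \cite{Agol}. We use three facts about $\Gamma_0$ and the universal cover $\widetilde{\mathcal C}$.

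\begin{enumerate}
\item[(C1)] For each $\kappa$ there is $R$ so that the convex hull of a $\kappa$-quasiconvex set of vertices of $\widetilde{\mathcal C}$ lies in the $R$-neighborhood of that set \cite{Haglund}.
\item[(C2)] Let $Z\subset\widetilde{\mathcal C}$ be a convex subcomplex, invariant under $H_0<\Gamma_0$, with $k$ orbits of vertices. Then $H_0$ lies in a subgroup $\Gamma'<\Gamma_0$ of index at most $k$, such that any element of $\Gamma'$ taking a vertex of $Z$ to a vertex of $Z$ belongs to $H_0$.
\item[(C3)] Every quasiconvex subgroup of $\Gamma_0$ is a retract of a finite index subgroup \cite{HW}.
\end{enumerate}

For (C2), recall that the canonical completion of $H_0\backslash Z$ is a cover of the Salvetti complex which contains $H_0\backslash Z$ and has the same vertex set \cite[\S6]{HW}, \cite{BHP}. One intersects its fundamental group with $\Gamma_0$. All three facts also hold for finite index subgroups of $\Gamma_0$.

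\subsection{Surface bundles}\label{subsec:bundles}

Let $f:M\to\bR/\bZ$ be a fibration. We call the induced map $\xi:\Gamma\to\bZ$ a \textit{fibered class}. Let $e$ be the Euler class of the plane field $\ker df$. Choose a smooth family of hyperbolic metrics on the fibers, and extend their Levi-Civita connections to a metric connection on $\ker df$. Its curvature gives a closed $2$-form $\omega_e$ which represents $e$ and is negative on $\ker df$.

Thurston \cite{Norm} proved that $|\langle e,\cdot\rangle|$ is bounded by the Thurston norm, and Gabai \cite{Gabai} proved that this norm can be computed using singular surfaces. Hence every map to $M$ from a closed oriented surface $R$ without sphere components satisfies
\begin{equation}\label{eq:euler}
|\langle e,[R]\rangle|\le|\chi(R)|.
\end{equation}

\section{The upper bound}\label{sec:upper}

Let $S$ be an essential surface of genus $g$ with fundamental group $H$. For $r\ge 0$, let $\cN_r$ be the set of cosets $H\gamma$ such that $\gamma o$ lies within distance $r$ of the convex hull of the limit set of $H$.

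\begin{lemma}\label{lem:count}
There are at most $g^{Cg}$ distinct subgroups $\gamma^{-1}H\gamma$ with $H\gamma\in\cN_r$, where $C$ depends only on $M$ and $r$.
\end{lemma}

\begin{proof}
Let $H\gamma\in\cN_r$. Theorem \ref{thm:filling} gives a $1$-Lipschitz homotopy equivalence $Y\to H\backslash\bH^3$ taking some $y_0\in Y$ within distance $r+1$ of the image of $\gamma o$. Let $\delta$ be the injectivity radius of $M$. The injectivity radius of $Y$ is at least $\delta$, so a maximal $\delta$-separated subset of $Y$ containing $y_0$ has $O(g)$ points. Join these points by all geodesic arcs of length at most $3\delta$. The resulting graph has bounded valence and carries $\pi_1Y$.

Move the image of $y_0$ to the image of $\gamma o$, and move the image of each other vertex to a nearest point of $H\backslash\Gamma o$. Each edge now determines an element of $\Gamma$ which moves $o$ a bounded distance. Thus $\gamma^{-1}H\gamma$ is the set of labels of based loops in a pointed graph with $O(g)$ edges, labelled from a fixed finite subset of $\Gamma$. There are $g^{O(g)}$ such graphs.
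\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
A subgroup of $\Gamma$ containing $H$ with finite index is the fundamental group of a compact aspherical $3$-manifold. Its Euler characteristic is an integer, so the index is at most $2g-2$. Let $H^+$ be the normalizer of $H$ in $\Gamma$.

Suppose first that $S$ is a virtual fiber. Then $\cN_0$ contains every coset, so $[\Gamma:H^+]\le g^{Cg}$ by Lemma \ref{lem:count}. The group $H^+/H$ acts freely and cocompactly on $S\times\bR$, so it has two ends. Its finite subgroups have order at most $2g-2$, and hence it has an infinite cyclic subgroup of index at most $4g-4$. The preimage of this subgroup has the form $H\rtimes\bZ$. By Stallings' theorem \cite{Stallings}, the lift of $S$ to the corresponding cover is homotopic to a fiber.

Now suppose that $S$ is quasi-Fuchsian. Then $H^+$ preserves the convex hull, on which $H$ acts cocompactly, so $[H^+:H]\le 2g-2$. Each conjugate of $H$ arises from $[H^+:H]$ cosets. Lemma \ref{lem:count} therefore gives $|\cN_r|\le g^{O(g)}$ for each fixed $r$.

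Let $U$ be the closed $1$-neighborhood of the convex hull, let $H_0=H\cap\Gamma_0$, and let $m=[\Gamma:\Gamma_0]$. Choose a bounded set $D_0\ni o$ meeting each $\Gamma_0$-orbit in $\bH^3$ once, and a vertex $z\in\widetilde{\mathcal C}$. Sending $\gamma D_0$ to $\gamma z$ defines a $\Gamma_0$-equivariant quasi-isometry $q:\bH^3\to\widetilde{\mathcal C}$. Since $U$ is convex, $q(U)$ is quasiconvex with a constant independent of $H$. It has at most $|\cN_r|$ orbits under $H_0$, where $r=1+\operatorname{diam}D_0$. By (C1), its convex hull has $k\le g^{O(g)}$ orbits of vertices. By (C2), there is a subgroup $\Gamma'\supset H_0$ of index at most $k$ in $\Gamma_0$ for which
\begin{equation}\label{eq:embed}
\gamma\in\Gamma',\quad \gamma U\cap U\ne\emptyset\quad\Longrightarrow\quad\gamma\in H.
\end{equation}

The group $\Gamma'$ has at most $m$ conjugates under $H$. Their intersection $\Gamma''$ is normalized by $H$ and has index at most $mk^m$ in $\Gamma$. Since $H$ preserves $U$, the subgroup $H\Gamma''$ also satisfies \eqref{eq:embed}. Hence $H\backslash U\cong S\times[0,1]$ embeds in the corresponding cover, whose degree is $g^{O(g)}$.
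\end{proof}

\section{Necks}\label{sec:necks}

In this section we give a criterion for large lifting degree. We begin with the property of embedded surfaces that will be used.

\begin{lemma}\label{lem:two}
Let $H'<\Gamma'$ be the fundamental group of an embedded quasi-Fuchsian surface in a closed orientable hyperbolic manifold $\Gamma'\backslash\bH^3$. If $L<\Gamma'$ is non-elementary and $L\cap H'$ has finite index in $L$, then this index is at most $2$.
\end{lemma}

\begin{proof}
The surface lifts to a family of disjoint separating planes in $\bH^3$, one of which has stabilizer $H'$. Let $P_1,\dots,P_k$ be its orbit under $L$, so that $k=[L:L\cap H']$. The groups $L$ and $L\cap H'$ have the same limit set. This infinite set therefore lies in the limit circle of every $P_i$.

Suppose that $k\ge3$. Some $P_i$ has all the other planes on one side, and by transitivity every $P_i$ does. The opposite sides are pairwise disjoint. Each of them abuts one of the two open disks bounded by the limit circle of $P_i$, and these $k$ disks are also pairwise disjoint. Choose a point in each of three disks, and join it within its disk to three fixed limit points of $L$. This embeds $K_{3,3}$ in the sphere, which is impossible.
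\end{proof}

Fix a group $G$ with a finite generating set $\cA$, a homomorphism $\lambda:G\to\bZ$, a generator $t\in\cA$ with $\lambda(t)=1$, and a subset $\cK\subset\cA$. Let $X$ be a transitive $G$-set, with the metric of its Schreier graph. An \textit{$(\epsilon,m,T)$-neck} on $X$ is a function $h:X\to\bR$ such that the following hold.

\begin{enumerate}
\item[(N1)] $|h(xs)-h(x)|\le2$ for all $x\in X$ and $s\in\cA^{\pm1}$.
\item[(N2)] $|h(xs)-h(x)-\lambda(s)|\le\epsilon$ whenever $0\le h(x)\le T$ and $s\in\cA^{\pm1}$.
\item[(N3)] The preimage of each unit interval in $[0,T]$ has at most $m$ points.
\item[(N4)] The balls about a point of $X$ grow faster than linearly.
\item[(N5)] There is $\Omega\subset X$ with $|\Omega|\ge3$ so that, for each integer $0\le j\le T$, the set $\Omega_j=\Omega t^j$ lies in $h^{-1}(j)$ and is invariant under $\cK$. Writing $\rho_j(s)$ for the permutation of $\Omega$ induced by $t^jst^{-j}$, the tuples $(\rho_j(s))_{s\in\cK}$ are pairwise distinct. Those entries which do not depend on $j$ generate $\Sym(\Omega)$.
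\end{enumerate}

\begin{proposition}\label{prop:neck}
Let $\theta:\Gamma\to G$ be an epimorphism such that $\xi=\lambda\circ\theta$ is a fibered class. There are $\epsilon\in(0,1)$, $C>0$ and a finite set $E\subset\Gamma$ with the following property. If some transitive $G$-set has an $(\epsilon,m,T)$-neck with $T>C$, then $M$ contains a quasi-Fuchsian surface $S$ of genus at most $Cm$, with fundamental group $H$, so that
\begin{enumerate}
\item $\deg(S)\ge T-C$;
\item some $\gamma\in E\setminus H$ lies in every subgroup of index less than $T-C$ which contains $H$;
\item the convex core of $H\backslash\bH^3$ has diameter at least $T/C-C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a lift $\tilde s\in\Gamma$ of each $s\in\cA$. Let $E=\{\tilde s:s\in\cK\}$ and $K=\langle E\rangle$. All constants below are independent of the neck.

\smallskip
\textit{A height function.} Regard $X$ as a $\Gamma$-set. It determines a connected cover $M_X$ of $M$, the quotient of $X\times\bH^3$ by the relation $(x\gamma,y)\sim(x,\gamma y)$. Let $f$ be the fibration, and lift it to $\tilde f:\bH^3\to\bR$, so that $\tilde f(\gamma y)=\tilde f(y)+\xi(\gamma)$. Choose a smooth compactly supported $\varphi\ge0$ on $\bH^3$ with $\sum_\gamma\varphi(\gamma^{-1}y)=1$, and put
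\[ F[x,y]=\sum_{\gamma\in\Gamma}\varphi(\gamma^{-1}y)\big(h(x\gamma)+\tilde f(\gamma^{-1}y)\big). \]
This is a well-defined smooth function on $M_X$, and
\begin{equation}\label{eq:F}
F[x,y]=h(x)+\tilde f(y)+\sum_{\gamma\in\Gamma}\varphi(\gamma^{-1}y)\big(h(x\gamma)-h(x)-\xi(\gamma)\big).
\end{equation}

Let $D\subset\bH^3$ be a closed ball which surjects onto $M$ and contains $o$ and all the points $\tilde s o$. Only finitely many $\gamma$ contribute to \eqref{eq:F} for $y$ near $D$. Let $\ell$ bound the word lengths of their images in $G$. By (N1), $F$ is uniformly Lipschitz, and there is $C_0$ with
\[ |F[x,y]-h(x)|\le C_0\qquad(x\in X,\ y\in D). \]
If $2\ell\le h(x)\le T-2\ell$, then (N1) and (N2) bound each relevant coefficient $h(x\gamma)-h(x)-\xi(\gamma)$ by $\ell\epsilon$. Hence $|dF-d\tilde f|=O(\epsilon)$ on $\{x\}\times D$.

Put $C_1=C_0+2\ell$ and $W=F^{-1}[C_1,T-C_1]$. By (N3), $W$ is compact. We choose $\epsilon$ so small that, on $W$, the form $dF$ is positive on the gradient of $f$ and $\omega_e$ is negative on $\ker dF$. Then $W$ is the product of a level set of $F$ with an interval.

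\smallskip
\textit{The surface.} Let $J$ be the set of integers in $[C_1+C_0,\,T-C_1-C_0]$. Consider the graph $\Theta$ with vertex set $\bigcup_{j\in J}\Omega_j$, in which $x$ is joined to $xs$ whenever $s\in\cK\cup\{t\}$ and both points are vertices. It is connected by (N5). Map it to $M_X$ by sending this edge to $\{x\}\times[o,\tilde so]$. Its image lies in one component $W_0\cong S\times[0,1]$ of $W$, where $S$ is a component of a level set.

Projection along the gradient of $f$ identifies $TS$ with the pullback of $\ker df$. Therefore
\[ \chi(S)=\langle e,[S]\rangle=\int_S\omega_e<0. \]
By (N3), the volume of $F^{-1}[C_1,C_1+1]$ is $O(m)$. By the coarea formula, some level set in this region has area $O(m)$. Thus the genus of $S$ is at least $2$ and at most $O(m)$.

If $S$ were not $\pi_1$-injective, the loop theorem would allow us to compress it in $M_X$. The result would be a homologous surface with no sphere components and smaller $|\chi|$, contradicting \eqref{eq:euler}. So $S$ is essential.

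Let $j_0=\min J$, choose $x_*\in\Omega_{j_0}$, and let $H=\pi_1(W_0,[x_*,o])<\Gamma$. Since $H$ fixes $x_*$, the set $X$ is a quotient of $H\backslash\Gamma$. By (N4), $S$ is not a virtual fiber. Hence it is quasi-Fuchsian.

\smallskip
\textit{The representations.} For $j\in J$ put $\gamma_j=\tilde t^{\,j-j_0}$, $x_j=x_*\gamma_j$ and $H_j=\gamma_j^{-1}H\gamma_j$. The group $H_j$ fixes $x_j$, and it contains the label of every loop in $\Theta$ based at $x_j$. Thus
\begin{equation}\label{eq:stab}
K\cap H_j=\Stab_K(x_j).
\end{equation}
The group $K$ maps onto $\Sym(\Omega_j)$, so it is not cyclic and is therefore non-elementary.

Let $V_j$ be the irreducible representation of $K$ on the functions $\Omega_j\to\bC$ with sum zero. These representations are pairwise non-isomorphic. To see this, use $t^j$ to identify $\Omega_j$ with $\Omega$. By the last clause of (N5), an isomorphism $V_j\to V_{j'}$ commutes with $\Sym(\Omega)$, so it is a scalar. Then $\rho_j=\rho_{j'}$, and so $j=j'$.

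\smallskip
\textit{Proof of (1).} Suppose that an elevation of $S$ is homotopic to an embedding in the cover corresponding to $\Gamma'<\Gamma$. After conjugating $\Gamma'$, the fundamental group of this elevation is $H\cap\Gamma'$. Let $L_j=K\cap\gamma_j^{-1}\Gamma'\gamma_j$, which is the stabilizer in $K$ of the coset $\Gamma'\gamma_j$. By Lemma \ref{lem:two} and \eqref{eq:stab}, the orbit $x_jL_j$ has at most two points. It is thus a proper subset of $\Omega_j$, and $V_j$ has a nonzero $L_j$-invariant vector. By Frobenius reciprocity, $V_j$ occurs in the permutation representation of $K$ on $\Gamma'\backslash\Gamma$. This holds for every $j\in J$, so
\[ [\Gamma:\Gamma']\ge|J|\ge T-C. \]

\smallskip
\textit{Proof of (2).} Since $K$ moves $x_*$, some $\gamma\in E$ is not in $H$. Let $\Gamma'$ contain $H$. There is a well-defined map from the vertices of $\Theta$ to $\Gamma'\backslash\Gamma$, taking the endpoint of a path from $x_*$ with label $\delta$ to $\Gamma'\delta$. On each $\Omega_j$ it is $K$-equivariant, and hence either injective or constant. It also commutes with $\tilde t$, so the same alternative holds for all $j$. In the injective case every $V_j$ occurs in $\bC[\Gamma'\backslash\Gamma]$, and the index is at least $|J|$. In the constant case $\gamma\in K<\Gamma'$.

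\smallskip
\textit{Proof of (3).} By \eqref{eq:stab}, the limit set of $H_j$ contains that of $K$. So the points $\gamma_jo$ lie within a bounded distance of the convex hull for $H$. The pullback of $F$ to $H\backslash\bH^3$ is uniformly Lipschitz, and it takes the value $j+O(1)$ at the image of $\gamma_jo$. The claim follows.
\end{proof}

We will verify (N4) by means of the following observation.

\begin{lemma}\label{lem:growth}
Suppose that $x\in X$ has infinite orbit under $s\in\cA$. Suppose also that there are $\mu>1$ and $A>0$ so that each $xs^k$, $k\ge0$, is within distance $A$ of some $xs^{k'}$ with $k'\ge\mu k-A$. Then (N4) holds.
\end{lemma}

\begin{proof}
Starting from a large $k_0$ and iterating $k\mapsto k'$ gives a sequence $(k_i)$ whose gaps grow exponentially. For large $R$, the $R^2$ points $xs^{k_i+l}$ with $R\le i<2R$ and $0\le l<R$ are distinct. They lie within distance $O(R)$ of $x$.
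\end{proof}

\section{Factorial lifting degree}\label{sec:factorial}

\subsection{A counter}

We first construct a single automorphism of a free group which has very long orbits on permutation representations, together with a word that detects one point of each orbit.

\begin{proposition}\label{prop:counter}
There are a free group $Q_0$ with a finite basis $\cK$, an automorphism $\psi_0$ of $Q_0$, and an element $\mathfrak c\in Q_0$ with the following property. For each $n\ge3$ there are a set $\Omega$ of size $n+8$, an integer $P\ge n!$, and a homomorphism $\rho:Q_0\to\Sym(\Omega)$, so that the homomorphisms $\rho_j=\rho\circ\psi_0^j$ satisfy:
\begin{enumerate}
\item $\rho_j=\rho_{j'}$ if and only if $j\equiv j'\pmod P$;
\item $\rho_j(\mathfrak c)$ is a $3$-cycle if $P$ divides $j$, and is trivial otherwise;
\item the images of the basis elements fixed by $\psi_0$ generate $\Sym(\Omega)$.
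\end{enumerate}
\end{proposition}

\begin{proof}
\textit{The program.} Consider the pairs $(i,\sigma)$ with $1\le i\le n$ and $\sigma\in\Sym(i)<\Sym(n)$. We make these the vertices of a graph, in which each vertex has three numbered \textit{ports}. Write $v=i\sigma$.
\begin{itemize}
\item If $v<i$, port $1$ is joined to port $3$ of $(i,\sigma\cdot(v\ \,v{+}1))$. If $v=i>1$, it is joined to port $2$ of $(i-1,\sigma)$.
\item If $i<n$, port $2$ is joined to port $1$ of $(i+1,\sigma)$.
\item If $v>1$, port $3$ is joined to port $1$ of $(i,\sigma\cdot(v{-}1\ \,v))$.
\end{itemize}
All other ports are unattached. Every edge uses port $1$ at exactly one end, and repeatedly leaving by port $1$ leads to $(1,\mathrm{id})$. So the graph is a tree.

A \textit{state} is a triple $(i,\sigma,k)$ consisting of a vertex and one of its ports. Let $I$ be the involution of the set of states which exchanges joined ports and fixes unattached ones. Let $R$ replace $k$ by $k+1$ modulo $3$. The map $\Phi=R\circ I$ walks around the boundary of a thickening of the tree. It is therefore a single cycle, of length $P=3\sum_{i\le n}i!$. Note that $\Phi^{-1}=I\circ R^2$.

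\smallskip
\textit{The encoding.} Let
\[ \Omega=\{1,\dots,n\}\sqcup\{d,d',e,e'\}\sqcup Z,\qquad Z=\{z_0,z_1,z_2,z_3\}. \]
Let $\hat\sigma$ be whichever of $\sigma$ and $\sigma\cdot(d\ d')$ is even. The \textit{code} of a state is the triple of permutations
\[ \big(\hat\sigma,\ (z_0\ i),\ (z_0\ k)\big). \]
Call a function from states to $\Sym(\Omega)$ a \textit{word function} if it is given by a word in the entries of the code and in \textit{constants}, that is, permutations which do not depend on the state. In everything below the words are independent of $n$; only the values of the constants depend on it. We claim that the codes of the images of a state under $I$ and $R$ are given by word functions.

Call a function $p$ from states to $\Omega\setminus Z$ a \textit{pointer} if $(z_0\ p)$ is a word function. Conjugating by constants shows that each $(z_l\ p)$ is then a word function. The functions $i$ and $k$, and all constant functions to $\Omega\setminus Z$, are pointers. Conjugating by $\hat\sigma$ shows that $v$ is a pointer. Conjugating by the cycle $(1\ 2\ \cdots\ n)$ and its inverse shows the same for $i\pm1$ and $v\pm1$, taken modulo $n$.

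Pointers can also be defined by cases. Given pointers $p,p',q,q'$, let $\operatorname{sel}(q,q')$ equal $q$ when $p=p'$ and $q'$ otherwise. Suppose first that $q\ne q'$ in every state. The product
\[ (z_1\ p)(z_2\ p')(z_3\ p)(z_2\ q)(z_3\ q') \]
fixes $z_0$ and takes $z_1$ to $\operatorname{sel}(q,q')$. Conjugating $(z_0\ z_1)$ by it shows that $\operatorname{sel}(q,q')$ is a pointer. If $q$ and $q'$ sometimes agree but never take the values $e,e'$, the same conclusion follows from
\[ \operatorname{sel}(q,q')=\operatorname{sel}\big(\operatorname{sel}(q,e),\operatorname{sel}(e',q')\big). \]

The cases in the definitions of $I$ and $R$ are decided by the value of $k$ and the equalities $v=i$, $v=1$, $i=1$ and $i=n$. So the new values of $i$ and $k$ are pointers. The new value of $\hat\sigma$ is $\hat\sigma\cdot(p\ p')(d\ d')$, where $(p,p')$ is $(v,v+1)$, $(v-1,v)$ or $(d,d')$, according to the case. Here $p$ and $p'$ are pointers which never agree, and $(p\ p')=(z_0\ p)(z_0\ p')(z_0\ p)$. This proves the claim.

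Let $p_0$ be the pointer equal to $d$ when $i=k=1$ and to $d'$ otherwise. The word function $(z_0\ p_0)(z_0\ d')$ is a $3$-cycle at the state $(1,\mathrm{id},1)$, and is trivial at all other states.

\smallskip
\textit{The automorphism.} Let $\cK$ consist of letters $x_1,x_2,x_3,y_1,y_2,y_3$, one letter for each constant used above, and two further constants generating $\Sym(\Omega)$. By the claim, there are triples of words $(W_l)$ and $(W'_l)$ which compute $\Phi$ and $\Phi^{-1}$ on codes. Define automorphisms of $Q_0$, fixing all letters not shown, by
\[ \psi_1:y_l\mapsto y_lW_l(x),\qquad \psi_2:x_l\mapsto x_lW'_l(y)^{-1},\qquad \psi_3:x_l\leftrightarrow y_l, \]
and put $\psi_0=\psi_1\circ\psi_2\circ\psi_3$.

To a state $\mathfrak s$ associate the homomorphism $Q_0\to\Sym(\Omega)$ which gives the constants their values and sends $(x,y)$ to $(\operatorname{code}\mathfrak s,1)$. Precomposing successively with $\psi_1,\psi_2,\psi_3$ changes this pair to
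\[ (\operatorname{code}\mathfrak s,\ \operatorname{code}\Phi\mathfrak s),\qquad(1,\ \operatorname{code}\Phi\mathfrak s),\qquad(\operatorname{code}\Phi\mathfrak s,\ 1). \]
So precomposition with $\psi_0$ induces $\Phi$. Let $\rho$ correspond to the state $(1,\mathrm{id},1)$, and let $\mathfrak c$ be the word computing $(z_0\ p_0)(z_0\ d')$.
\end{proof}

\subsection{The manifold}

Let $Q=Q_0*\langle a,b\rangle$, where $\langle a,b\rangle$ is free of rank two, and put $w=\mathfrak c\,a^{-1}\mathfrak c^{-1}a$. Extend $\psi_0$ to an automorphism $\psi$ of $Q$ by $\psi(a)=a$ and $\psi(b)=bw$. Let
\[ G=\langle Q,t\mid tqt^{-1}=\psi(q)\text{ for }q\in Q\rangle,\qquad\cA=\cK\cup\{a,b,t\}, \]
and let $\lambda$ be the exponent sum of $t$.

\begin{lemma}\label{lem:realize}
There are a closed hyperbolic $3$-manifold $M$ and an epimorphism $\theta:\Gamma\to G$ such that $\lambda\circ\theta$ is a fibered class.
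\end{lemma}

\begin{proof}
Identify $Q$ with the fundamental group of a handlebody $V$. The outer class of $\psi$ is induced by an orientation preserving homeomorphism $\phi$ of $V$ \cite{Griffiths}. Twists about compressing disks act trivially on $\pi_1V$. Some homeomorphism of $V$ is pseudo-Anosov on $\partial V$ \cite{FL}, so there are two disks whose boundaries fill $\partial V$. A twist about one, followed by an inverse twist about the other, is a homeomorphism $\phi_1$ which is pseudo-Anosov on $\partial V$.

After composing $\phi$ with a disk twist if necessary, we may assume that it does not take the attracting lamination of $\phi_1$ to the repelling one. For large $k$, the map $\phi\phi_1^k$ then acts loxodromically on the curve graph of $\partial V$, and so it is pseudo-Anosov \cite{MM}. Let $M$ be its mapping torus on $\partial V$, which is hyperbolic by Thurston's theorem \cite{Fibered}. The inclusion of $M$ into the mapping torus on $V$ induces $\theta$.
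\end{proof}

\subsection{The neck}

\begin{proof}[Proof of Theorem \ref{thm:factorial}]
Take $M$ from Lemma \ref{lem:realize} and $\epsilon$ from Proposition \ref{prop:neck}, and fix an integer $N\ge\max(2,1/\epsilon)$. For large $n$, take $\Omega$, $P$ and $\rho_j$ from Proposition \ref{prop:counter}. Let $\omega_0$ be a point moved by $\rho_0(\mathfrak c)$.

We define an action of $G$ on $X=\Omega\times\bZ$, referring to the second coordinate as the \textit{level}. Put
\[ (\omega,k)t=(\omega,k+N),\qquad(\omega,k)q=\big(\omega\rho_{\lfloor k/N\rfloor}(q),\,k\big)\quad(q\in Q_0). \]
Let $a$ send $(\omega_0,k)$ to $(\omega_0,k+1)$ for every $k$, and fix all other points. The relations $tqt^{-1}=\psi(q)$ hold for $q\in Q_0$ and for $q=a$. The action so far is already transitive. It remains to define $b$.

Call $k$ \textit{active} if $P$ divides $\lfloor k/N\rfloor$. The permutation $w$ changes levels by at most $1$. From its definition,
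\begin{itemize}
\item $w$ fixes every point of level $k$ if neither $k$ nor $k-1$ is active;
\item $(\omega_0,k)w=(\omega_0,k+1)$ if $k$ is active.
\end{itemize}
In particular, $w$ fixes all points with $N<k<NP$. The permutation $t'=wt$ raises levels by $N-1$, $N$ or $N+1$, and it agrees with $t$ when $N<k<NP$. Therefore the set $Y$ of points with $3N\le k<4N$ meets each orbit of $t'$, as well as each orbit of $t$, exactly once. Define a bijection $b$ of $X$ by
\[ (yt^l)b=y(t')^l\qquad(y\in Y,\ l\in\bZ). \]
Then $tb=bt'$, which is the relation $tbt^{-1}=bw$. So $G$ acts on $X$. The map $b$ fixes all points with $N<k<NP$, and it preserves the set of points with $k\ge3N$.

Put $T=P-10$, and let $h(\omega,k)$ be the point of $[-2,T+2]$ nearest to $k/N-5$. Then $h$ is invariant under $Q_0$ and $b$, while $a$ changes it by at most $1/N$. Conditions (N1), (N2) and (N3) follow, with $m=(N+1)(n+8)$. Condition (N5) holds for the set $\Omega\times\{5N\}$, by Proposition \ref{prop:counter}.

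For (N4), follow the forward $t'$-orbit of a point $(\omega_0,k)\in Y$. As long as the orbit avoids the levels congruent to $N$ modulo $NP$, its first coordinate remains $\omega_0$, and its level rises by $N+1$ at active levels and by $N$ at the others. But it can never reach such a level. It would have to come from a level congruent to $0$, which is active, by a step of size $N$; or from a level congruent to $-1$, which is not active, by a step of size $N+1$.

Among any $P$ consecutive steps, at least one starts at an active level. Hence
\[ (\omega_0,k+lN)b=(\omega_0,k')\quad\text{with}\quad k'\ge k+lN+\lfloor l/P\rfloor\qquad(l\ge0). \]
Lemma \ref{lem:growth} applies with $s=a$ and $\mu=1+1/(NP)$.

Proposition \ref{prop:neck} now gives a quasi-Fuchsian surface of genus $O(n)$ with lifting degree at least $n!-O(1)$. Taking $n$ to be a small multiple of $g$ proves the theorem. Parts (2) and (3) of that proposition give Theorem \ref{thm:sep} in this setting.
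\end{proof}

\section{Arbitrary manifolds}\label{sec:every}

We now change notation, and let $G$ be the right-angled Artin group
\[ G=\big\langle u,v,a_1,a_2,a_3,b_1,b_2\ \big|\ [u,v],\ [u,a_i],\ [v,b_j]\big\rangle. \]
Let $\cA$ be this generating set, and put $t=u$ and $\cK=\{a_1,a_2,b_1\}$. Define $\lambda(u)=\lambda(v)=1$ and $\lambda(a_i)=\lambda(b_j)=0$.

\begin{lemma}\label{lem:raag}
Every $M$ has a finite cover whose fundamental group admits an epimorphism $\theta$ onto $G$ such that $\lambda\circ\theta$ is a fibered class.
\end{lemma}

\begin{proof}
By Section \ref{subsec:special}, we may assume that $\Gamma$ satisfies (C3), has a fibered class $\xi$, and maps onto a free group of rank five. Map $M$ to the corresponding rose, take the preimages of the midpoints of its edges, and compress them. Among the resulting components we find disjoint embedded essential surfaces $R_1,\dots,R_5$ whose rational homology classes are linearly independent.

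No $R_i$ is a virtual fiber. Otherwise, in some finite cover an elevation of $R_i$ would be a fiber. The elevations of the other surfaces would be parallel to it, contradicting independence. So the $R_i$ are quasi-Fuchsian. In particular $\xi$ is nonzero on each $\pi_1R_i$, since a closed surface subgroup of the fiber group has finite index in it.

By the Klein combination theorem, suitable conjugates $\Lambda_i$ of the groups $\pi_1R_i$ generate a convex cocompact free product $\Lambda=\Lambda_1*\dots*\Lambda_5$. By (C3), $\Lambda$ is a retract of a finite index subgroup $\Gamma_1$. Each $R_i$ lifts homeomorphically to the corresponding cover $M_1$, with fundamental group $\Lambda_i$. The lifts are disjoint and homologically independent, so the complement of their union is connected. Thus $\Gamma_1$ is an HNN extension of the fundamental group $\Delta$ of this complement, with stable letters $s_1,\dots,s_5$.

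Using the retraction, choose $\eta:\Gamma_1\to\bZ$ which vanishes on $\Lambda_1,\Lambda_2,\Lambda_3$ and equals $\xi$ on $\Lambda_4,\Lambda_5$. Define
\[ \theta_1(\gamma)=u^{\xi(\gamma)-\eta(\gamma)}v^{\eta(\gamma)}\ \ (\gamma\in\Delta),\qquad\theta_1(s_i)=a_iu^{\xi(s_i)}\ \ (i\le3),\qquad\theta_1(s_{3+j})=b_jv^{\xi(s_{3+j})}\ \ (j\le2). \]
The two copies of each edge group in $\Delta$ are mapped in the same way, because $\xi$ and $\eta$ are defined on all of $\Gamma_1$. The image is a nontrivial subgroup of $\langle u\rangle$ for the first three edges, and of $\langle v\rangle$ for the last two. It follows that $\theta_1:\Gamma_1\to G$ is a homomorphism with $\lambda\circ\theta_1=\xi$. Its image contains $u^d$ and $v^d$ for some $d\ge1$, and hence contains $s^d$ for every $s\in\cA$.

Let $G_d<G$ consist of the elements all of whose exponent sums are divisible by $d$. Define $\delta:G_d\to G$ as follows. Read a word from left to right, keeping track of each exponent sum modulo $d$. Retain only those letters $s^{\pm1}$ which move the exponent sum of $s$ between $-1$ and $0$, where $s$ moves it from $-1$ to $0$ and $s^{-1}$ moves it back. This rule respects free cancellation and the commutation relations. So $\delta$ is a homomorphism, with $\delta(s^d)=s$ and $\lambda\circ\delta=\lambda/d$.

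On the finite index subgroup $\theta_1^{-1}(G_d)$, the map $\theta=\delta\circ\theta_1$ is onto $G$. The class $\lambda\circ\theta=\xi/d$ is fibered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
Replace $M$ by the cover from Lemma \ref{lem:raag}, and take $\epsilon$ from Proposition \ref{prop:neck}. For large $y$, let $\cP$ be the set of primes in $(y,2y]$. Put $\ell=|\cP|$, which is of order $y/\log y$, and let $T=2^{\lfloor\ell/2\rfloor}$. The $G$-set $X$ will have two parts, one responsible for (N5) and the other for (N4).

\smallskip
\textit{The first part.} Let $\Omega$ be a set of size $1+\sum_{p\in\cP}p$. Let $\sigma\in\Sym(\Omega)$ have a fixed point $\omega_0$ and one cycle of each length $p\in\cP$, and let $\tau$ be a cycle of length $|\Omega|$. On $\Omega\times\bZ$ put
\[ (\omega,k)u=(\omega,k+1),\qquad(\omega,k)v=(\omega\sigma,k+1),\qquad(\omega,k)b_1=(\omega\sigma^{-k}\tau\sigma^k,\,k). \]
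Let $a_1$ and $a_2$ act on the first coordinate by two generators of $\Sym(\Omega)$. The defining relations among these five generators hold. We give $(\omega,k)$ height $k$.

No nontrivial power of $\sigma$ commutes with $\tau$, because $\sigma$ has a fixed point. The order of $\sigma$ exceeds $T$, so the permutations $\sigma^{-k}\tau\sigma^k$ with $0\le k\le T$ are distinct. This gives (N5).

\smallskip
\textit{A product close to $1$.} The numbers $p/(p-1)$, for $p\in\cP$, are multiplicatively independent, as one sees by considering the largest prime in a relation. Their product is at most $e^{\ell/y}$, which tends to $1$. So for large $y$, the $2^\ell$ products over subsets of $\cP$ are distinct points of $[1,2]$. Taking the ratio of two closest ones, we obtain
\[ \mu=\prod_{i=1}^r\frac{\beta_i}{\alpha_i},\qquad1<\mu\le1+\frac1{2^\ell-1}, \]
where each pair $\{\alpha_i,\beta_i\}$ has the form $\{p-1,p\}$ and no prime $p$ is used twice. By appending a factor with $\alpha_i=\beta_i=1$ if necessary, we make $r$ odd. Write $\mu_i$ for the product of the first $i$ factors, so that $\mu_0=1$ and $\mu_r=\mu$. For large $y$,
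\begin{equation}\label{eq:small}
|\mu_i-1|\le\epsilon\quad(0\le i\le r),\qquad(\mu-1)(T+2)\le\epsilon.
\end{equation}

\smallskip
\textit{The second part.} Let $Y_1,\dots,Y_r$ be copies of $\bZ$. For odd $i$, let $u$ and $v$ act on $Y_i$ by adding $\alpha_i$ and $\beta_i$ respectively. For even $i$, let them act by adding $\beta_i$ and $\alpha_i$ respectively. Let $a_1,a_2,b_1$ act trivially. We give $k\in Y_i$ height $\mu_{i-1}k/\alpha_i$, and we put
\[ X=(\Omega\times\bZ)\sqcup Y_1\sqcup\dots\sqcup Y_r. \]

Let $Y_0$ and $Y_{r+1}$ both denote $\{\omega_0\}\times\bZ$, on which $u$ and $v$ add $1$, and set $\beta_0=\alpha_{r+1}=1$. For $0\le i\le r$, the sets $\beta_i\bZ\subset Y_i$ and $\alpha_{i+1}\bZ\subset Y_{i+1}$ are both orbits of $u$ if $i$ is even, and both orbits of $v$ if $i$ is odd. Consider the exchange
\begin{equation}\label{eq:swap}
\beta_ik\in Y_i\ \longleftrightarrow\ \alpha_{i+1}k\in Y_{i+1}\qquad(k\in\bZ).
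\end{equation}
Let $a_3$ perform these exchanges for all even $i$, and let $b_2$ perform them for all odd $i$; each fixes all remaining points. Then $a_3$ commutes with $u$, and $b_2$ commutes with $v$. So $G$ acts on $X$. The action is transitive, since $\alpha_i$ and $\beta_i$ are coprime.

\smallskip
\textit{The neck.} Let $h(x)$ be the point of $[-2,T+2]$ nearest to the height of $x$. The generators $u$ and $v$ raise heights by one of the numbers $\mu_i$, and $a_1,a_2,b_1$ preserve heights. The exchange \eqref{eq:swap} preserves heights when $i<r$. When $i=r$, it exchanges the heights $\mu k$ and $k$. Conditions (N1) and (N2) now follow from \eqref{eq:small}. Condition (N3) holds with $m=O(\ell y)=O(y^2/\log y)$.

If $k$ is divisible by $\alpha_1\cdots\alpha_r$, then the exchanges for $i=r,r-1,\dots,0$ carry $(\omega_0,k)$ to $(\omega_0,\mu k)$. Since $\mu>1$, Lemma \ref{lem:growth} applies with $s=u$, and (N4) holds.

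Proposition \ref{prop:neck} gives a quasi-Fuchsian surface of genus $O(y^2/\log y)$ with lifting degree at least $2^{\lfloor\ell/2\rfloor}-O(1)$. Take $y$ to be a small multiple of $\sqrt{g\log g}$. Then the genus is at most $g$, and $\ell$ is of order $\sqrt{g/\log g}$. This proves the theorem. Parts (2) and (3) of Proposition \ref{prop:neck} complete the proof of Theorem \ref{thm:sep}.
\end{proof}

\end{document}
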